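# Gaussian fluctuations for the mean-field travelling salesman and matching problems, with and without budgets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give the edges of $K_n$ independent weights with $\mathbb P(\xi\le t)\sim t^d$ as $t\to0$. For every $d>0$ we prove that the length of the optimal travelling salesman tour is asymptotically Gaussian, and we give a formula for the limiting variance. We prove the same for the minimum perfect matching. We then impose any fixed number of random budget constraints. We find the sharp asymptotic optimum for spanning trees, matchings and tours, and we prove a central limit theorem for budgeted matchings and tours with power-law costs.

## 1. Introduction

### Previous results

*First order.* Frieze [F85] found the limit $\zeta(3)$ for the minimum spanning tree. Limits for matchings and tours were predicted by Mézard and Parisi [MP] and by Krauth and Mézard [KM]. Aldous [A] proved the $\zeta(2)$ limit for bipartite matching. Wästlund [W10], using a theorem of Frieze [F04], proved that the optimal tour length tends to $2.0415\ldots$ when $d=1$. He treated $d\ge1$ in [W09, W12], and Larsson [L] treated matchings for $d<1$.

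*Fluctuations.* Janson [J] proved a central limit theorem for the minimum spanning tree. Cao [C] proved one for edge cover and for the diluted matching problem, in which a vertex may stay unmatched for a fixed penalty. Mordant [M] recently proved one for bipartite matching with uniform weights, using an exact change of variables.

For perfect matchings of $K_n$, a Gaussian limit was conjectured by Hessler and Wästlund (see [C]) and is recorded as open in [JLS]. Malatesta, Parisi and Sicuro [MPS] predicted the variance by the replica method. For tours the problem is recorded as open in [DT]. As far as I know, even the order of the variance was unknown.

*Budgets.* Frieze and Tkocz [FT1] found the asymptotic minimum weight of a spanning tree under one random cost constraint. For matchings and tours, Frieze, Pegden, Sorkin and Tkocz [FPST] determined the constrained optimum up to constant factors. Sharp asymptotics, several constraints and correlated costs are raised as open problems in [FT1, FT2, FPST].

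### New results

A *solution* is a perfect matching of $K_n$ (the case $b=1$, with $n$ even) or a Hamilton cycle (the case $b=2$). The weights $w_e>0$ are i.i.d. with a continuous distribution function $F_n$. We assume that there are positive constants $d,\kappa,c_*,C_*$ such that
$$
nF_n(t)\to t^d\ \ (t>0),\qquad c_*\min(t^\kappa,n)\le nF_n(t)\le C_*t^d\ \ (t\ge1),\qquad \mathbb Ew_e^4\le n^{C_*}. \tag{H}
$$
This holds for $w=n^{1/d}\xi$ whenever $\xi$ is atomless, $\mathbb P(\xi\le t)\sim t^d$ and $\mathbb E\xi^4<\infty$. Let $H$ be the almost surely unique optimal solution and let $L=w(H)$.

Let $\mu$ be the measure on $(0,\infty)$ with $\mu(0,t]=t^d$. Given a random variable $X$, take the points $t_i$ of a Poisson process of intensity $\mu$ and independent copies $X_i$ of $X$. List the numbers $t_i-X_i$ as $Y_1<Y_2<\cdots$. They form a Poisson process whose mean number of points below $y$ is
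$$\Lambda(y)=\mathbb E(y+X)_+^d .$$
Thus $\tau_i=\Lambda(Y_i)$ are the arrival times of a rate-one Poisson process. The *cavity equation* is $X\overset{\rm law}=Y_b$.

**Theorem 1.** Assume (H), with any $d>0$ and $b\in\{1,2\}$. Then
$$
\frac{\mathbb EL}{n}\to\beta,\qquad \frac{\operatorname{Var}L}{n}\to\sigma^2\in(0,\infty),\qquad \frac{L-\mathbb EL}{\sqrt n}\Rightarrow N(0,\sigma^2).
$$
The constants depend only on $b$ and $d$:
$$
\beta=\frac{d\,\mathbb E(X+X')_+^{d+1}}{2(d+1)},\qquad
\sigma^2=\operatorname{Var}(Y_1+\dots+Y_b)-\frac{\mathbb E(X+X')_+^{d+2}}{(d+1)(d+2)}. \tag{1}
$$
Here $X'$ is an independent copy of $X$, and $X$ is any weak limit point, as $a\to\infty$, of the variables $X_a$ of Section 3. Such limit points exist and solve the cavity equation.

For uniform or exponential weights, this says that $\sqrt n$ times the centred optimum is asymptotically $N(0,\sigma^2)$. For matchings $\sigma^2=2\zeta(2)-2\zeta(3)$, which confirms the prediction of [MPS]. For tours $\sigma^2$ is the explicit integral (12), numerically about $3.7$.

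Now let each edge carry independent, positive, atomless variables $\xi_0,\dots,\xi_r$, with finite fourth moments and $\mathbb P(\xi_i\le t)\sim t^{d_i}$. Put $d=\sum_i d_i$ and
$$W=\min\{\xi_0(S):\ \xi_i(S)\le C_i\text{ for }1\le i\le r\}.$$
Here $S$ ranges over perfect matchings, Hamilton cycles or spanning trees. For spanning trees set
$$\beta=\frac1d\sum_{k\ge1}\frac{\Gamma(k-1+1/d)}{k!\,k^{1+1/d}}.$$
Define $C_0$ by
$$
\prod_{i=0}^r\Gamma(1+d_i)\Big(\frac{C_i}{d_i}\Big)^{d_i}=\Gamma(1+d)\Big(\frac\beta d\Big)^d n^{d-1}. \tag{2}
$$

**Theorem 2.**

(a) For all three structures, if $C_i=o(n)$ for $0\le i\le r$, then $W/C_0\to1$ in probability.

(b) Consider matchings or tours, with $\xi_i$ distributed as $U^{1/d_i}$ for $U$ uniform on $[0,1]$. In (2), replace $\beta$ by $\beta_n=\mathbb EL/n$, computed for the weights $(nU)^{1/d}$. Suppose that $C_i\le n(\log n)^{-A}$ for $0\le i\le r$, where $A>1+1/\min_i d_i$. Then
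$$\sqrt n\,\Big(\frac W{C_0}-1\Big)\Rightarrow N\Big(0,\frac{d^2\sigma^2}{d_0^2\beta^2}\Big).$$

For trees with $r=1$ and $d_0=d_1$, part (a) gives the formula of [FT1, Theorem 2] and removes the logarithmic losses in its range. Proposition 11 gives a first-order result for correlated costs.

### Method

We compare $L$ with the optimum $L_a$ of Wästlund's diluted problem with penalty $a$. For fixed $a$ the difference is of order $n$, far larger than the fluctuations. We show that its *variance* is nevertheless a small multiple of $n$ when $a$ is large. By the Efron–Stein inequality, this follows once we know that $H$ has few heavy edges (Section 2) and that the two optimizers share almost all their edges (Section 4). The variance formula comes from showing that the Hoeffding decomposition of $L_a$ concentrates on graphs with one more vertex than edges (Section 5).

We use two standard facts from [AS]. Sparse weighted random graphs converge locally to Poisson Galton–Watson trees, and the Poisson weighted infinite tree satisfies the mass transport principle. Constants $c,C$ may change from line to line, and "w.h.p." means with probability tending to one.

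## 2. Repairing partial solutions

A *partial solution* $P$ is a matching if $b=1$, and a spanning union of disjoint paths if $b=2$. Single vertices count as paths. Its *defect* is $k=bn/2-|P|$. Put $\ell_k=\log(en/k)$ and $q=1+1/\kappa$.

**Lemma 3.** For each $A$ there is $C$ such that, with probability $1-O(n^{-A})$, every partial solution $P$ of defect $k\ge1$ satisfies
$$L\le w(P)+Ck\ell_k^q.$$

The proof uses Pósa's rotations [P] and a union bound in the style of [LS].

*Proof.* Let $K$ be a large constant. For a given $k$, put
$$\ell=\ell_k,\qquad p=K\ell/n,\qquad m=\lfloor1/p\rfloor,\qquad J=\lceil\ell\rceil+1.$$
By (H) we can choose $t_k\le(K\ell/c_*)^{1/\kappa}$ with $F_n(t_k)=p$. Call an edge *cheap* if its weight is at most $t_k$. Colour each cheap edge red independently with probability $1/2$.

*Step 1: expansion.* With probability $1-O(n^{-A})$ the following holds for all $k$: every vertex set of size $s\in[\min(k/2,m),m]$ has at least $K\ell s/16$ red neighbours outside itself.

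Indeed, the number of such neighbours is binomial with mean at least $K\ell s/8$. A given set therefore fails with probability at most $e^{-K\ell s/64}$. For large $K$,
$$\log(en/s)\le\max\{2\ell,\log(2eK\ell)\}\le K\ell/128 .$$
Also $s\ell\ge\frac12\log n$. So the total failure probability is at most $n^{2-K/256}$.

*Step 2: rotations.* A vertex is *free* if its degree in $P$ is less than $b$. A pair $xy\notin P$ is *good* if $P+xy$ is a partial solution or a solution. Each free vertex lies in at least $k/2$ good pairs.

Let $xy$ be good, and let $z\notin\{x,y\}$ be nonadjacent to $y$ in $P$. We claim that either $yz$ is good, or $z$ has a neighbour $z'$ such that $P+yz-zz'$ is a partial solution for which $xz'$ is good. If $yz$ is not good, choose $z'$ as follows.

- If $b=1$, take the partner of $z$.
- If $b=2$ and $z$ is on the path containing $y$, take its neighbour towards $y$.
- Otherwise $z$ is an interior vertex of another path. If that path contains $x$, take the neighbour away from $x$. If not, take either neighbour.

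We call this move a *rotation*. It changes the edges at three vertices only.

*Step 3: boosters.* A *booster* of $P$ is a pair that is good for some partial solution reachable from $P$ by at most $2J$ rotations, each adding a red edge not in $P$. We claim that if the expansion property holds and no red edge outside $P$ is a booster, then $P$ has at least $2^{-15}n^2$ boosters.

Let $P'$ be reachable from $P$ by at most $J$ such rotations, and let $x$ be free in $P'$. Let $S_j$ be the set of $y$ such that $xy$ is good for some $P_y$ reachable from $P'$ by at most $j$ such rotations. Then $|S_0|\ge k/2$.

For $j<J$, take $S\subseteq S_j$ of size $\min(|S_j|,m)$ and fix $P_y$ for each $y\in S$. For each such $y$, discard $x$, $y$, the neighbours of $y$ in $P$ and in $P_y$, and the vertices at which $P_y$ and $P'$ differ. This discards at most $(3J+6)|S|$ vertices.

By Step 2, each remaining red neighbour $z$ of $S$ yields a vertex $z'\in S_{j+1}$ adjacent to $z$ in $P'$. Each $z'$ arises from at most two vertices $z$. For large $K$ we get
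$$|S_{j+1}|\ge\tfrac12\big(K\ell/16-3J-6\big)|S|\ge (K\ell/64)\min(|S_j|,m).$$
Hence $|S_{J-1}|\ge m$ and $|S_J|\ge n/128$. Apply this first with $P'=P$. Then apply it to each resulting $P_y$ with its free vertex $y$. This gives at least $\frac12(n/128)^2$ boosters.

*Step 4: union bound.* Fix $P$. Let $E_P$ be the event that $P$ has at least $2^{-15}n^2$ boosters and that none outside $P$ is cheap. The boosters are determined by the red edges outside $P$. Given these edges, every other pair outside $P$ is cheap independently with probability at least $p/2$. So $\mathbb P(E_P)\le e^{-cKn}$ with $c$ absolute. Moreover $E_P$ is independent of $w(P)$.

Put $B=K^{2/\kappa}$. By (H), $\mathbb Ee^{-w_e/B}\le CB^d/n$. Therefore
$$\sum_P\mathbb P(w(P)\le Bn)\le e^n\sum_{j\le n}\frac{n^{2j}}{j!}\Big(\frac{CB^d}{n}\Big)^j\le(C'B^d)^n ,$$
with $C'$ independent of $K$. For large $K$, the probability that $E_P$ occurs for some $P$ of weight at most $Bn$ is thus at most $e^{-n}$.

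Outside the exceptional events, every $P$ of weight at most $Bn$ has a cheap booster. Its defect can then be lowered from $k$ to $k-1$ at extra cost at most $(2J+1)t_k\le CK^{1/\kappa}\ell_k^q$.

We have $\sum_{j\le k}\ell_j^q\le Ck\ell_k^q\le C'n$. So for large $K$ a complete repair costs at most $Bn/2$. Starting from the empty graph gives $L\le Bn/2$. Any $P$ with $w(P)\le L$ can therefore be repaired without its weight exceeding $Bn$, which proves the lemma for such $P$. For other $P$ there is nothing to prove. ∎

Since $\mathbb EL^4$ is polynomially bounded, Lemma 3 gives $\mathbb EL=O(n)$. Applying the lemma to $H$ minus its $k$ heaviest edges shows that, with probability $1-O(n^{-A})$,
$$\text{for every }k,\text{ the }k\text{-th heaviest edge of }H\text{ has weight at most }C\ell_k^q. \tag{3}$$

Let $L^{(e)}$ be the optimum among solutions avoiding the edge $e$. There is a *threshold* $\theta_e$, depending only on the other weights, such that
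$$L=L^{(e)}-(\theta_e-w_e)_+ .$$
Almost surely, $e\in H$ if and only if $w_e<\theta_e$.

**Lemma 4.** $\displaystyle\lim_{T\to\infty}\limsup_n\, n\,\mathbb E\big[(\theta_e-w_e)_+^2;\ \theta_e>T\big]=0$.

*Proof.* For $t\ge1$ let $u=((C_*t^d+1)/c_*)^{1/\kappa}$. If $u\le n^{1/\kappa}$, then (H) gives $F_n(u)-F_n(t)\ge1/n$. By independence, symmetry and (3),
$$\mathbb P(\theta_e>u)\le n\,\mathbb P(e\in H,\ w_e>t)\le Ce^{-ct^{1/q}}+Cn^{-A}.$$
Thus $\mathbb P(\theta_e>u)\le Ce^{-u^c}+Cn^{-A}$ for $1\le u\le n^{1/\kappa}$.

The range $T<\theta_e\le n^{1/\kappa}$ contributes at most $C_*\mathbb E[\theta_e^{d+2};\,T<\theta_e\le n^{1/\kappa}]$. For large $A$ this has the required limit.

The remaining range contributes at most $n\,(\mathbb E(\theta_e)_+^4)^{1/2}\,\mathbb P(\theta_e>n^{1/\kappa})^{1/2}$. This is $o(1)$ for large $A$, because $\theta_e$ is at most the weight of a fixed solution avoiding $e$. ∎

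## 3. The diluted problem

Fix $a>0$. For an edge set $N$ of maximum degree at most $b$, let
$$\operatorname{cost}(N)=w(N)+a\sum_v(b-\deg_Nv).$$
Let $L_a$ be the minimum cost and $M_a$ the minimizer, so $L_a\le L$. Only the sparse graph $G_a=\{e:w_e<2a\}$ matters.

As before, $L_a=L_a^{(e)}-(\theta^a_e-w_e)_+$ for a threshold $\theta_e^a$. Let $\Delta_v=L_a(K_n)-L_a(K_n-v)$. Deleting a selected edge makes each endpoint pay $a$, so $|\theta_e^a|\le2a$ and $|\Delta_v|\le ba$.

Consider the problem on a finite rooted tree. Let $X_v$ be the optimal cost of the subtree at $v$, minus its optimal cost when the capacity $b$ at $v$ is lowered to $b-1$. Each unit of capacity at $v$ either pays $a$ or is used on a child $z$, at net cost $w_{vz}-X_z$. Writing $\min^{[b]}$ for the $b$-th smallest value (infinite if there are fewer than $b$ values), we get
$$X_v=\min\Big\{a,\ {\min_z}^{[b]}(w_{vz}-X_z)\Big\}\in[-a,a]. \tag{4}$$

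Let $\mathcal T$ be the Poisson weighted infinite tree: the weights from each vertex to its children form an independent Poisson process of intensity $\mu$. Edges of weight at least $2a$ do not affect (4).

**Lemma 5.** Run (4) on $\mathcal T$ from arbitrary values in $[-a,a]$ at depth $R$. Almost surely the root value converges as $R\to\infty$, uniformly in these values, to a limit $X_a$.

For $d\geq 1$ this is due to Wästlund [W09, W12]. The proof below uses a conservation identity of the kind in [S] and works for all $d>0$.

*Proof.* Let $X^{(j)}$ be the root value when all values at depth $j$ equal $a$. The recursion reverses order, so $X^{(2j)}\downarrow X^+$ and $X^{(2j+1)}\uparrow X^-\le X^+$. Any boundary values at depth $j+1$ give a root value between $X^{(j)}$ and $X^{(j+1)}$. It therefore suffices to show that $X^+=X^-$.

Let $\Lambda_\pm(y)=\mathbb E(y+X^\pm)_+^d$. The value $X^+$ is obtained by (4) from the children's values $X^-$. Hence $\Lambda_-(X^+)$ has the law of $\min(\tau_b,\Lambda_-(a))$. The same holds with the signs exchanged. With $\widetilde X^-$ an independent copy of $X^-$,
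$$\mathbb E\min(\tau_b,\Lambda_-(a))=\mathbb E(X^++\widetilde X^-)_+^d=\mathbb E\min(\tau_b,\Lambda_+(a)).$$
It follows that $\Lambda_-(a)=\Lambda_+(a)$, that is, $\mathbb E(a+X^-)^d=\mathbb E(a+X^+)^d$. Since $-a\le X^-\le X^+$, the two are equal almost surely. ∎

Until Section 6, the symbols $X,\Lambda,Y_i$ refer to $X=X_a$. Thus $X\overset{\rm law}=\min(a,Y_b)$. Write $\bar Y_i=\min(Y_i,a)$ and $Q(u)=\mathbb P(\tau_b\ge u)$.

**Locality.** Suppose the radius-$R$ ball around $v$ in $G_a$ is a tree. Fixing the selected edges outside this tree only lowers capacities at depth $R$. In (4), this amounts to the boundary value $a$ where capacity remains and $-a$ where none does.

A difference of two minima over the same set lies between the smallest and largest pointwise differences. So $\Delta_v$ lies between the extreme values of $\sum_{i\le b}\bar Y_i$ over such boundary conditions. The same argument applies to $\theta_e^a$, whose tree value is the sum of the values (4) at the two ends of $e$.

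Define the *radius-$R$ version* of such a quantity by using the boundary value $a$, and set it to $0$ if the ball is not a tree. Lemma 5 and local convergence give the following.

**(Loc)** As $n\to\infty$ and then $R\to\infty$, the variables $\Delta_v$ and $\theta_e^a$ are approximated in $L^1$ by their radius-$R$ versions. Jointly with the neighbourhoods in $G_a$, they converge in law to $\sum_{i\le b}\bar Y_i$ and $X+X'$ respectively.

Let $X_{u\to v}$ be the limit value at $u$ in the component of $\mathcal T-uv$ containing $u$. Ties have probability zero, so $M_a$ converges locally, jointly with $G_a$, to
$$\mathcal M=\{uv:\ w_{uv}<X_{u\to v}+X_{v\to u}\}.$$

**Lemma 6.** As $a\to\infty$ we have $\Lambda(a)\to\infty$, and every absolute moment of $X,\bar Y_1,\dots,\bar Y_b$ stays bounded.

*Proof.* The first claim follows from $\Lambda(a)\ge(2a)^d\,\mathbb P(X=a)\ge(2a)^de^{-\Lambda(a)}$.

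Put $T(x)=\mathbb P(X\ge x)$. For all $x,y$,
$$T(x)\le Q(\Lambda(x))\le Q\big((x+y)_+^dT(y)\big). \tag{5}$$
Taking $y=x$ shows that $T(x)\to0$ as $x\to\infty$, uniformly in $a$.

For large $a$ there is $m<a$ with $\Lambda(m)=Q^{-1}(1/2)$, and then $T(m)=1/2$. By (5) with $y=m$,
$$Q^{-1}(1/2)=\int T(t-m)\,\mu(dt)\le\int\min\{T(-m),Q(t^d/2)\}\,\mu(dt).$$
By dominated convergence, $T(-m)$ is bounded away from zero. Hence $m\ge-C$, and (5) gives $T(x)\le Q((x-C)_+^d/2)$.

For the lower tail, $\mathbb P(Y_1\le-x)\le\Lambda(-x)=\int T(x+t)\,\mu(dt)$. Both tails decay faster than any power, uniformly in large $a$. ∎

Let $D_a=\sum_v(b-\deg_{M_a}v)$. The root of $\mathcal T$ has degree less than $b$ in $\mathcal M$ only if $Y_b\ge a$. Therefore
$$\lim_n\mathbb ED_a/n\le b\,Q(\Lambda(a))\to0\qquad(a\to\infty). \tag{6}$$
The cycles of $M_a$ are disjoint, and $G_a$ has $O(1)$ cycles of each fixed length in expectation. So $M_a$ has $o(n)$ cycles in expectation. Deleting one edge from each gives a partial solution of expected defect $\mathbb ED_a/2+o(n)$. Since $k\ell_k^q\le C\sqrt{kn}$, Lemma 3 and (6) give
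$$w(M_a)\le L_a\le L,\qquad \lim_{a\to\infty}\limsup_n\frac{\mathbb E[L-w(M_a)]}n=0. \tag{7}$$

## 4. Stability, uniformly in the penalty

We show that every nearly optimal solution is close to $M_a$. This is a form of Aldous's asymptotic essential uniqueness [A]. The estimates must be uniform in $a$, because the error in (7) vanishes only as $a\to\infty$.

At a vertex $u$ of $\mathcal T$, rank all incident edges by $y_{uv}=w_{uv}-X_{v\to u}$. Call the ordered values $Y_1(u)<Y_2(u)<\cdots$. An edge $uv$ lies in $\mathcal M$ exactly when it has rank at most $b$ at $u$ and $y_{uv}<a$. In that case $X_{u\to v}=\bar Y_{b+1}(u)$. Otherwise $X_{u\to v}=\bar Y_b(u)$.

Define
$$\pi_u=\tfrac12\big(\bar Y_b(u)+\bar Y_{b+1}(u)\big)\le a,\qquad s_{uv}=w_{uv}-\pi_u-\pi_v .$$
Then $s_{uv}=h_{uv}+h_{vu}$, where
$$
h_{uv}=\tfrac12(y_{uv}+X_{u\to v})-\pi_u=
\begin{cases}\frac12(y_{uv}-\bar Y_b(u))\le0,&uv\in\mathcal M,\\[2pt]
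\frac12(y_{uv}-\bar Y_{b+1}(u))\ge0,&uv\notin\mathcal M.\end{cases} \tag{8}
$$
Also $\pi_u=a$ whenever $\deg_{\mathcal M}u<b$.

**Lemma 7.** For each $\varepsilon>0$ there are $k$, $\eta>0$ and $a_0$ with the following property. For all $a\ge a_0$, the probability that the root starts a path of $k$ edges, all with $|s_e|\le\eta$, is at most $\varepsilon$.

*Proof.* Call $u$ *regular* if $Y_{b+1}(u)<a$. Call an edge *tight* if both ends are regular and it has rank $b$ or $b+1$ at each end.

A tight edge has rank $b$ at both ends if it lies in $\mathcal M$, and rank $b+1$ at both ends otherwise. So tight edges form a graph of maximum degree two, and ranks alternate along its paths. For a tight edge,
$$|w_{uv}-X_{u\to v}-X_{v\to u}|=Y_{b+1}(u)-Y_b(u).$$
The left side is symmetric in $u$ and $v$. Hence the gap $Y_{b+1}-Y_b$ is constant along a tight path. Let $\gamma$ be the gap at the root.

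*Long tight paths are unlikely.* Take $k$ even. A tight path from the root $v_0$ follows one of two rays. The edge $v_0v_1$ has rank $b$ or $b+1$ at $v_0$. For $j\ge1$, the vertex $v_{j+1}$ is the child of $v_j$ with the $b$-th smallest $y$-value among the children.

Fix one of these rays. Let $Z_j<Z_j'$ be the $b$-th and $(b+1)$-th smallest values among the children of $v_j$. Put $E_j=\Lambda(Z'_j)-\Lambda(Z_j)$.

The variables $E_1,E_2,\dots$ are independent standard exponentials, independent of $(\gamma,Z_1,Z_2,\dots)$. To see this, place the children of a vertex at their $y$-values and mark them by their subtrees. This is a marked Poisson process. Given its first $b$ points and their marks, the $\Lambda$-distance to the next point is a standard exponential. The value passed to the parent and the continuation of the ray depend only on those first $b$ marked points. Induction along the ray gives the assertion.

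Let $m(v)=\Lambda(Y_{b+1}(v))-\Lambda(Y_b(v))$. Suppose the first $k$ edges of the ray are tight. There is a fixed set of $k/2$ indices $j$ for which $v_{j-1}v_j$ has rank $b+1$. At each of these, $Y_b(v_j)=Z_j$ and $Y_{b+1}(v_j)=Z_j+\gamma<Z_j'$. Thus
$$E_j\ge\Lambda(Z_j+\gamma)-\Lambda(Z_j)=m(v_j).$$
By the independence just proved, the probability that this happens with $m(v_j)\ge\delta$ for at least $k/4$ of these indices is at most $e^{-\delta k/4}$.

In the remaining case, at least $k/4$ vertices within tight distance $k$ of the root have $m(v)<\delta$. At the root, $m$ is a standard exponential. By mass transport, the expected number of such vertices is at most $(2k+1)\delta$. So the root starts a tight path of length $k$ with probability at most
$$2e^{-\delta k/4}+12\delta .$$
Choose $\delta$ and then $k$ to make this less than $\varepsilon/2$. The choice does not depend on $a$.

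*From tight edges to small slack.* Call a vertex *clean* if it is regular, $Y_{b+2}-Y_{b+1}>2\eta$, and, when $b=2$, also $Y_2-Y_1>2\eta$. By (8), an edge with $|s_e|\le\eta$ between two clean vertices is tight.

For every $\rho>0$ there is $C_\rho$, independent of $a$, such that
$$\Lambda(y+h)\le(1+\rho)\Lambda(y)+C_\rho h^d\qquad(h\ge0). \tag{9}$$
Recall that $\Lambda(Y_i)=\tau_i$ and $\Lambda(a)\to\infty$. By (9), the probability $\zeta$ that the root is not clean tends to zero as $(\eta,a)\to(0,\infty)$.

For $\eta\le1$, every edge at the root with $|s_e|\le\eta$ has $y$-value at most $Y_{b+1}+2$. By (9), the number of such edges is at most $\#\{i:\tau_i\le2\tau_{b+1}+C\}$, which has a bounded second moment.

Call a vertex *spoiled* if it is not clean, or is joined to an unclean vertex by an edge with $|s_e|\le\eta$. By mass transport and Cauchy–Schwarz, the root is spoiled with probability at most $C\sqrt\zeta$. Hence, except with probability $C(2k+1)\sqrt\zeta$, no vertex within tight distance $k$ of the root is spoiled. In that case any path as in the lemma is tight. Choose $\eta$ and $a_0$ so that $C(2k+1)\sqrt\zeta<\varepsilon/2$. ∎

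**Proposition 8.** For each $\varepsilon>0$ there are $\delta>0$ and $a_0$ such that, for all $a\ge a_0$,
$$\limsup_n\frac1n\,\mathbb E\max\big\{|H'\triangle M_a|:\ H'\text{ a solution},\ w(H')\le L+\delta n\big\}\le\varepsilon .$$
In particular, any solution of weight $L+o_{\mathbb P}(n)$ differs from $H$ in $o_{\mathbb P}(n)$ edges.

*Proof.* Take $k$ and $\eta$ from Lemma 7 applied with $\varepsilon/4$. On $K_n$, let $\pi_u\le a$ be the radius-$R$ version of the potential above, and put $s_{uv}=w_{uv}-\pi_u-\pi_v$. For $N$ of maximum degree at most $b$, define
$$\operatorname{err}(N)=\sum_{e\in N}(s_e)_++\sum_{e\notin N}(-s_e)_++\sum_u(a-\pi_u)(b-\deg_Nu).$$
All terms are nonnegative. Direct expansion gives
$$\operatorname{cost}(N)-\operatorname{err}(N)=b\sum_u\pi_u-\sum_e(-s_e)_+,$$
which does not depend on $N$. Hence every solution $H'$ satisfies
$$\sum_{e\in H'\triangle M_a}|s_e|\le\operatorname{err}(H')+\operatorname{err}(M_a)=w(H')-L_a+2\operatorname{err}(M_a). \tag{10}$$
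Edges outside $G_a$ contribute nothing to $\operatorname{err}(M_a)$. All other terms are bounded, and their counterparts on $\mathcal T$ vanish by (8) and the sentence after it. By (Loc), $\mathbb E\operatorname{err}(M_a)/n\to0$ as $n\to\infty$ and then $R\to\infty$.

Call an edge *light* if it lies in $G_a$ and $|s_e|\le\eta/2$. Mark a vertex if its degree in $M_a$ is less than $b$, or if it meets an edge of $H'\triangle M_a$ that is not light. By (10), the number of marked vertices is at most
$$D_a+\frac{w(H')}a+\frac4\eta\big(w(H')-L_a+2\operatorname{err}(M_a)\big). \tag{11}$$

The graph $H'\triangle M_a$ has maximum degree at most four, and its unmarked vertices have even degree. So each of its non-isolated vertices either lies within distance $k$ of a marked vertex in this graph, or starts a non-backtracking walk of $k$ light edges.

The number of vertices of the first kind is at most $4^{k+1}$ times (11). By (6), (7) and $\mathbb EL=O(n)$, its expected maximum over $H'$ is asymptotically at most $\varepsilon n/4$ when $a$ is large, $\delta$ is small and $R\to\infty$.

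The second condition does not involve $H'$. By Lemma 7, the expected number of vertices satisfying it is asymptotically at most $\varepsilon n/4$, as $n\to\infty$ and then $R\to\infty$.

Finally, $|H'\triangle M_a|$ is at most twice the number of non-isolated vertices. ∎

## 5. Fluctuations of the diluted problem

**Proposition 9.** For fixed $a$, we have $\operatorname{Var}L_a/n\to\sigma_a^2$, where
$$\sigma_a^2=\operatorname{Var}\Big(\sum_{i\le b}\bar Y_i\Big)-\frac12\int\mathbb E(X+X'-x)_+^2\,\mu(dx)\ \ge\ \frac12\int\big(\mathbb E(X+X'-x)_+\big)^2\mu(dx).$$

*Proof.* Write the Hoeffding decomposition as $L_a-\mathbb EL_a=\sum_Sf_S$, where $S$ runs over nonempty edge sets. Let $\nu(S)=\mathbb Ef_S^2$, and let $v(S)$ be the number of vertices covered by $S$.

*The vertex sum.* We have
$$\frac1n\sum_Sv(S)\nu(S)=\mathbb E\operatorname{Var}(\Delta_1\mid\text{weights not at vertex }1)\to\operatorname{Var}\Big(\sum_{i\le b}\bar Y_i\Big).$$
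For the limit, resample the edges at vertex $1$. The old and new neighbourhoods converge to independent trees, and (Loc) applies.

*The edge sum.* For $s,t\in[0,1]$ put
$$\Phi_n(s,t)=\frac1n\sum_S|S|\,\nu(S)\,s^{|S|-1}t^{v(S)-2}.$$
Fix an edge $e$. Keep $e$ and its ends. Keep each other vertex with probability $t$, and each other edge between kept vertices with probability $s$. Resample the weights of all edges not kept, and let $\widetilde\theta_e^a$ be the new threshold.

A set $S\ni e$ is kept entirely with probability $s^{|S|-1}t^{v(S)-2}$. Also $\sum_{S\ni e}f_S$ equals $-(\theta_e^a-w_e)_+$ minus its average over $w_e$, and this average is $O(1/n)$. By orthogonality and symmetry,
$$\Phi_n(s,t)=\frac{n-1}2\,\mathbb E\big[(\theta^a_e-w_e)_+(\widetilde\theta^a_e-w_e)_+\big]+o(1).$$

Explore the old and new sparse graphs simultaneously from the ends of $e$. In the local limit, a vertex reached along kept edges has children common to both graphs at intensity $st\,\mu$. In each graph it also has private children at intensity $(1-st)\mu$. The explorations below private children w.h.p. do not meet, so their subtrees are independent in the limit.

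This joint law depends only on $st$. By (Loc), $\Phi_n(s,t)\to\varphi(st)$ for a function $\varphi$ with
$$\varphi(1)=\frac12\int\mathbb E(X+X'-x)_+^2\,\mu(dx),\qquad\varphi(0)=\frac12\int\big(\mathbb E(X+X'-x)_+\big)^2\mu(dx).$$
The function $\varphi$ is continuous at $1$. This follows from (Loc), since the two radius-$R$ neighbourhoods agree with probability tending to one as $st\to1$.

*Comparing the two sums.* Let $\rho_n$ be the measure giving mass $|S|\nu(S)/n$ to $S$. We have $\int(1-s^{|S|-1})\,d\rho_n\to\varphi(1)-\varphi(s)$. By continuity at $1$, the size $|S|$ is tight under $\rho_n$. Moreover
$$\int\big(2^{-(|S|-1)}-2^{-(v(S)-2)}\big)^2d\rho_n=\Phi_n(\tfrac14,1)-2\Phi_n(\tfrac12,\tfrac12)+\Phi_n(1,\tfrac14)\to0 .$$
Together these give $\rho_n\{v(S)\ne|S|+1\}\to0$. Since $|v(S)-|S|-1|\le|S|$ for every $S$,
$$\operatorname{Var}L_a=\sum_S\nu(S)=\sum_Sv(S)\nu(S)-\sum_S|S|\nu(S)+o(n).$$
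This proves the formula. The inequality follows from $\operatorname{Var}L_a/n\ge\Phi_n(0,1)$. ∎

The next result was proved by Cao [C] for matchings with exponential weights. We give a direct proof in our setting.

**Proposition 10.** For fixed $a$, $(L_a-\mathbb EL_a)/\sqrt n\Rightarrow N(0,\sigma_a^2)$.

*Proof.* Let $\mathcal F_v$ be generated by the weights inside $\{1,\dots,v\}$. Since $L_a(K_n-v)$ does not involve the edges at $v$, the martingale differences of $L_a$ are
$$I_v=\mathbb E[\Delta_v\mid\mathcal F_v]-\mathbb E[\Delta_v\mid\mathcal F_{v-1}],\qquad|I_v|\le2ba.$$
By the martingale central limit theorem for bounded differences [McL], it suffices to show that $n^{-1}\sum_v I_v^2\to\sigma_a^2$ in probability. The mean converges by Proposition 9.

Let $g_v$ be the radius-$R$ version of $\Delta_v$, and let $\Sigma_R$ be $\sum_v I_v^2$ with $\Delta_v$ replaced by $g_v$. By (Loc), $n^{-1}\mathbb E|\sum_v I_v^2-\Sigma_R|\to0$ as $n\to\infty$ and then $R\to\infty$. It remains to prove that $\operatorname{Var}\Sigma_R=O(n)$ for fixed $a$ and $R$.

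Resample one edge $e$, and let $A_v$ be the absolute change in $g_v$. All $A_v$ vanish unless the old or new weight of $e$ is below $2a$, an event of probability $O(1/n)$. Even then, $A_v$ vanishes outside the radius-$R$ balls around the ends of $e$ in $G_a-e$. These balls are independent of both weights of $e$, and their sizes have bounded second moments. So $\mathbb E(\sum_vA_v)^2=O(1/n)$.

Enlarge the filtration to reveal both weights of $e$ at the same time. The change in $\Sigma_R$ is at most
$$C\sum_v\big(\mathbb E[A_v\mid\mathcal F_v]+\mathbb E[A_v\mid\mathcal F_{v-1}]\big).$$
For nonnegative $A_v$ and any filtration $(\mathcal G_v)$, the dual form of Doob's inequality gives $\|\sum_v\mathbb E[A_v\mid\mathcal G_v]\|_2\le2\|\sum_vA_v\|_2$. The change in $\Sigma_R$ therefore has second moment $O(1/n)$. Summing over $e$ in the Efron–Stein inequality gives $\operatorname{Var}\Sigma_R=O(n)$. ∎

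## 6. Proof of Theorem 1

We first show that
$$\lim_{a\to\infty}\limsup_n\frac{\operatorname{Var}(L-L_a)}n=0. \tag{$*$}$$
Write $\theta=\theta_e$ and $\theta^a=\theta^a_e$. By the Efron–Stein inequality,
$$\frac{\operatorname{Var}(L-L_a)}n\le n\,\mathbb E\big((\theta-w_e)_+-(\theta^a-w_e)_+\big)^2 .$$
For $T\ge1$, the right side is at most
$$C_*T^d\,\mathbb E\big[(\theta_+-\theta_+^a)^2;\ \theta,\theta^a\le T\big]+n\mathbb E\big[(\theta-w_e)_+^2;\ \theta>T\big]+C_*\mathbb E\big[(\theta^a)^{d+2};\ \theta^a>T\big].$$
Let $n\to\infty$, then $a\to\infty$, then $T\to\infty$. The second term vanishes by Lemma 4. The third vanishes by (Loc) and Lemma 6.

For the first term, note that
$$\mathbb E|H\triangle M_a|=\binom n2\,\mathbb E|F_n(\theta)-F_n(\theta^a)|.$$
Also $nF_n(t)\to t^d$ uniformly on $[0,T]$. Proposition 8 therefore gives
$$\lim_{a\to\infty}\limsup_n\mathbb E\big[\,|\theta_+^d-(\theta_+^a)^d|;\ \theta,\theta^a\le T\big]=0 .$$
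Since $x\mapsto x^{1/d}$ is uniformly continuous on $[0,T^d]$, the first term vanishes for each fixed $T$. This proves $(*)$.

By $(*)$, Proposition 9 and the triangle inequality for standard deviations, $\sigma_a$ converges to a finite limit $\sigma$, and $\operatorname{Var}L/n\to\sigma^2$. The central limit theorem follows from $(*)$ and Proposition 10. By (7) and (Loc),
$$\lim_n\frac{\mathbb EL}n=\lim_{a\to\infty}\frac12\int x\,\mathbb P(X_a+X_a'>x)\,\mu(dx).$$

By Lemma 6, the laws of $X_a$ are tight. Along any sequence with $X_a\Rightarrow X$, the functions $\Lambda$ converge, and hence so do the variables $Y_i=\Lambda^{-1}(\tau_i)$. So $X\overset{\rm law}=Y_b$. All the relevant moments converge by Lemma 6. Evaluating the integrals against $\mu$ gives (1).

Finally, $\mathbb P(X>x)=Q(\Lambda(x))>0$ for all $x$. The lower bound in Proposition 9 then gives $\sigma^2>0$. ∎

**The case $d=1$.** The cavity equation becomes $\Lambda'(x)=Q(\Lambda(-x))$. Put $V(u)=\int_u^\infty Q$. Differentiation shows that $V(\Lambda(x))+V(\Lambda(-x))$ is constant, and letting $x\to\infty$ shows that the constant is $b$. This determines $\Lambda$.

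For $b=1$ we get $\Lambda(x)=\log(1+e^x)$. So $X$ is logistic, with variance $2\zeta(2)$, and $\mathbb P(X+X'>x)=-\frac{d}{dx}\frac{x}{e^x-1}$. Hence $\mathbb E(X+X')_+^3=12\zeta(3)$ and $\sigma^2=2\zeta(2)-2\zeta(3)$.

For $b=2$, define $\psi=\psi(u)>0$ by $(2+u)e^{-u}+(2+\psi)e^{-\psi}=2$, and let $u_0$ be the fixed point of $\psi$. The inverse of $\Lambda$ is
$$x(u)=\int_{u_0}^u\frac{e^{\psi(v)}}{1+\psi(v)}\,dv.$$
Since $\frac16\mathbb E(X+X')_+^3=\int\Lambda(x)\Lambda(-x)\,dx$, we obtain
$$\sigma^2_{\rm TSP}=\operatorname{Var}\big(x(\tau_1)+x(\tau_2)\big)-\int_0^\infty u\,\psi(u)\,x'(u)\,du. \tag{12}$$
A rough quadrature, which is not part of the theorem, gives $10.9-7.2=3.7$.

## 7. Budgets

The law of large numbers $L/n\to\beta$ in probability also holds for spanning trees under (H), by the standard argument. The tree weight is $\int_0^\infty(N_t-1)\,dt$, where $N_t$ counts the components of the graph $\{e:w_e\le t\}$. For fixed $t$,
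$$\frac{N_t}{n}\to\sum_{k\ge1}\frac{k^{k-2}}{k!}\,t^{d(k-1)}e^{-kt^d}\quad\text{in probability.}$$
Counting components by their spanning trees gives $\mathbb E(N_t-1)\le Cne^{-nF_n(t)/2}$. By (H), this controls the range $T\le t\le n^{1/\kappa}$ and shows that the graph is connected w.h.p. at $t=n^{1/\kappa}$. Integrating the limit gives the stated $\beta$.

### First order

In the next result the coordinates of the cost vector may be dependent.

**Proposition 11.** Let the edges carry i.i.d. vectors $v_e\in(0,\infty)^{r+1}$, whose law may depend on $n$. Suppose that for each $\lambda\in(0,\infty)^{r+1}$ the variable $\lambda\cdot v_e/g(\lambda)$ satisfies (H) with exponent $d$, where $g$ is positive and differentiable. Let $S_\lambda$ minimize $\lambda\cdot v(S)$ over matchings, tours or spanning trees. Then
$$v(S_\lambda)/n\to\beta\nabla g(\lambda)\quad\text{in probability.}$$

Each $S_\lambda$ is Pareto optimal, so the points $\beta\nabla g(\lambda)$ lie on the limiting Pareto frontier. The hypothesis holds, for example, for $v=n^{1/d}\xi$ when $\xi$ has finite fourth moments and a joint density that is nonzero and homogeneous of degree $d-r-1$ near the origin.

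*Proof.* For each fixed $\lambda'$ we have $\lambda'\cdot v(S_\lambda)\ge(\beta g(\lambda')-o_{\mathbb P}(1))n$. For $\lambda'=\lambda$ there is asymptotic equality. Take $\lambda'=\lambda\pm\varepsilon e_i$, subtract, and let $\varepsilon\to0$. ∎

*Proof of Theorem 2(a).* Put $\alpha_i=d_i/d$, $s_i=C_i/(\alpha_i\beta n)$ and $v_i=\xi_i/s_i$. Then $s_i\to0$, and the budgets become $v_i(S)\le\alpha_i\beta n$. Equation (2) reads
$$n\prod_i\Gamma(1+d_i)s_i^{d_i}=\Gamma(1+d).$$
Dirichlet's integral then gives $n\mathbb P(\lambda\cdot v\le t)\to t^d\prod_i\lambda_i^{-d_i}$. For $t\ge1$ and $\kappa=\min_i d_i$,
$$c\min(t^\kappa,n)\le c'\prod_i\min(t,1/s_i)^{d_i}\le n\mathbb P(\lambda\cdot v\le t)\le Ct^d .$$
Each $1/s_i$ is polynomially bounded. So Proposition 11 applies with $g(\lambda)=\prod_i\lambda_i^{\alpha_i}$.

Take $\lambda=(1,\dots,1)$. Every $S$ has $\sum_iv_i(S)\ge(\beta-o_{\mathbb P}(1))n$. Hence every feasible $S$ has $v_0(S)\ge(\alpha_0\beta-o_{\mathbb P}(1))n$.

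Now take $\lambda=(1-\varepsilon,1,\dots,1)$. For $i\ge1$ we get $v_i(S_\lambda)/n\to\alpha_i\beta(1-\varepsilon)^{\alpha_0}$, so $S_\lambda$ is feasible w.h.p. Also $v_0(S_\lambda)/n\to\alpha_0\beta(1-\varepsilon)^{\alpha_0-1}$. Letting $\varepsilon\to0$ completes the proof. ∎

### Fluctuations

*Proof of Theorem 2(b).* Rescale as above, with $\beta_n$ in place of $\beta$. Put $z_e=\sum_iv_{e,i}$ and $\Theta_e=v_e/z_e$. Let $T=\min_i1/s_i$, so that $T/(\log n)^q\to\infty$.

On the event $z_e\le T$, the law of $(z_e,\Theta_e)$ is exactly the product of $\mu/n$ and the Dirichlet$(d_0,\dots,d_r)$ law. The latter has mean $\alpha=(\alpha_0,\dots,\alpha_r)$.

Define an *ideal model* in which $z_e$ is distributed as $(nU)^{1/d}$ and $\Theta_e$ is an independent Dirichlet vector. Couple the two models so that they have the same edges with $z_e\le T$, carrying the same vectors. By (3), their $z$-optimal solutions coincide w.h.p. We work in the ideal model, with $z$-optimizer $H$ and $L=z(H)$. Thus $\mathbb EL=\beta_nn$.

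Summing the budget constraints gives, w.h.p.,
$$W/s_0\ge L-(1-\alpha_0)\beta_nn. \tag{13}$$
We show that (13) is sharp up to $o_{\mathbb P}(\sqrt n)$. Let
$$N(S)=v(S)-z(S)\alpha=\sum_{e\in S}z_e(\Theta_e-\alpha).$$
This vector lies in the hyperplane $\Pi$ of vectors with coordinate sum zero.

**Claim.** For fixed $u\in\Pi$ and $\varepsilon>0$, w.h.p. there is a solution $H'$, using only edges with $z_e\le T$, such that
$$z(H')\le L+\varepsilon\sqrt n,\qquad |N(H')-N(H)-u\sqrt n|\le\varepsilon\sqrt n .$$

*Proof of the claim.* The covariance of $\Theta$ is nondegenerate on $\Pi$. So there is an affine function $\chi$ with
$$\mathbb E\chi(\Theta)=0,\qquad\beta(1+1/d)\,\mathbb E[\chi(\Theta)(\Theta-\alpha)]=u.$$
Let $K$ be a large constant and put $f=1+\chi/K\in[\frac12,2]$. Mark each edge independently with probability $K/\sqrt n$. Set $z'_e=z_ef(\Theta_e)^{-1/d}$ on marked edges and $z'_e=z_e$ on the others. Let $H'$ be the $z'$-optimal solution.

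The weights $z'$ are i.i.d. and satisfy (H). Hence $z'(H')/n\to\beta$ in probability, and (3) holds for $H'$. In particular, w.h.p. $H'$ uses only edges with $z_e=O((\log n)^q)$, and $\sum_{e\in H\cup H'}z_e^4=O(n)$.

Condition on $z_e'=t$, where $t^d\le n/2$. The edge is then marked with probability $K/\sqrt n$. If it is marked, $\Theta_e$ has density $f$ with respect to the Dirichlet law. Conditioning on all of $z'$ and applying Chebyshev's inequality gives, for bounded $\phi$,
$$\sum_{e\in H'\text{ marked}}z'_e\,\phi(\Theta_e)=K\beta\sqrt n\;\mathbb E[f\phi]+o_{\mathbb P}(\sqrt n).$$
Conditioning on $z$ gives in the same way
$$\sum_{e\in H\text{ marked}}z_e\,\phi(\Theta_e)=K\beta\sqrt n\;\mathbb E\phi+o_{\mathbb P}(\sqrt n).$$
Since $z'(H')\le z'(H)$,
$$
\begin{aligned}
z(H')-L&\le[z(H')-z'(H')]+[z'(H)-z(H)]\\
&=K\beta\sqrt n\;\mathbb E\big[f(f^{1/d}-1)+f^{-1/d}-1\big]+o_{\mathbb P}(\sqrt n).
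\end{aligned}
$$
The expectation is $O(K^{-2})$. This gives the first inequality of the claim for large $K$.

Proposition 8 now gives $|H\triangle H'|=o_{\mathbb P}(n)$. By Cauchy–Schwarz, $\sum_{e\in H\triangle H'}z_e^2=o_{\mathbb P}(n)$. Both $H$ and $H'$ are determined by $z$, the marks, and the vectors $\Theta_e$ on marked edges. Given this information, the unmarked $\Theta_e-\alpha$ are independent and centred. So the unmarked edges contribute $o_{\mathbb P}(\sqrt n)$ to $N(H')-N(H)$. The marked edges contribute
$$K\beta\sqrt n\;\mathbb E\big[f^{1+1/d}(\Theta-\alpha)\big]+o_{\mathbb P}(\sqrt n)=\big(u+O(1/K)+o_{\mathbb P}(1)\big)\sqrt n .$$
This proves the claim.

Define $N^*\in\Pi$ by $N^*_i=\alpha_i(\beta_nn-L)-2\varepsilon\sqrt n$ for $i\ge1$. The vector $(N^*-N(H))/\sqrt n$ is tight. This follows from Theorem 1, from (3), and from the independence of $\Theta$ and $z$.

Apply the claim to a finite net in a large ball of $\Pi$. With probability at least $1-\varepsilon$ for large $n$, we obtain a solution $H'$, common to both models, with
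$$L\le z(H')\le L+\varepsilon\sqrt n,\qquad|N(H')-N^*|\le\varepsilon\sqrt n.$$
For $i\ge1$ it follows that
$$\alpha_i\beta_nn-3\varepsilon\sqrt n\le v_i(H')\le\alpha_i\beta_nn .$$
Thus $H'$ is feasible, and $v_0(H')\le L-(1-\alpha_0)\beta_nn+(3r+1)\varepsilon\sqrt n$. Together with (13), this gives
$$\frac W{C_0}-1=\frac{L-\mathbb EL}{\alpha_0\beta_nn}+o_{\mathbb P}(n^{-1/2}).$$
The result follows from Theorem 1. ∎
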